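# A long product of terms in arithmetic progression is never a perfect power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Erdős's conjecture that there is an absolute constant $k_0$ such that a product of $k\ge k_0$ consecutive positive terms of a coprime arithmetic progression is never a perfect power. The proof allows negative terms, an arbitrary $k$-smooth factor, and the omission of $O(k/\log k)$ terms. It also determines the rational points on $y^\ell=x(x+1)\cdots(x+k-1)$ for all large $k$ and all $\ell\ge2$.

## 1. Introduction

Erdős and Selfridge [ES] proved that a product of two or more consecutive positive integers is never a perfect power. A well-known conjecture attributed to Erdős asserts that
$$n(n+d)\cdots(n+(k-1)d)=y^\ell,\qquad \gcd(n,d)=1,\quad d\ge 1,\quad \ell\ge2, \tag{1}$$
has no solution in positive integers once $k$ exceeds an absolute constant.

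The conjecture follows from the $abc$ conjecture, by an argument of Granville (see [BS]). Unconditionally, $k$ is bounded in terms of $d$ (Marszalek [Ma]), and in terms of $\ell$ and the number of prime factors of $d$ (Shorey and Tijdeman [ST]). There are no positive solutions with $4\le k\le34$ (see Győry, Hajdu and Pintér [GHP]). For large $k$ and unrestricted $n,d$, the best previous results are the following.

* Bennett and Siksek [BS] excluded prime exponents $\ell>\exp(10^k)$.
* Pratt [P2], in November 2026, excluded exponents $\ell\le(\log\log k)^{1/5}$.

We treat all exponents.

**Theorem 1.** *There is an absolute constant $k_0$ such that (1) has no solution in positive integers with $k\ge k_0$.*

This follows from a more general statement. Write $P(b)$ for the largest prime factor of $b$, with $P(\pm1)=1$.

**Theorem 2.** *For every $A\ge1$ there are constants $k_0(A)$ and $C_0(A)$ with the following property. Let $k\ge k_0(A)$, $\ell\ge2$, $d\ge1$ and $n$ be integers with $\gcd(n,d)=1$. Let $S\subseteq\{0,\dots,k-1\}$ satisfy $|S|\ge k-Ak/\log k$. If*
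$$\prod_{i\in S}(n+id)=by^\ell\neq0,\qquad P(b)\le k, \tag{2}$$
*with $b,y\in\mathbb Z$, then $|n|+kd\le C_0(A)k$. In particular, the product has no prime factor greater than $k$.*

Pratt [P2] obtained the last conclusion for $\ell\le(\log\log k)^{1/5}$ with at most $0.2k/\log k$ terms omitted.

**Corollary 3.** *The following hold for all sufficiently large $k$ and all $\ell\ge2$.*

*(a) If (2) holds with $S=\{0,\dots,k-1\}$, then $d\le2$, and every $|n+id|$ is less than the least prime exceeding $k$.*

*(b) Every integer solution of (1) with $y\ne0$ has $\ell=d=2$. Moreover, either $4\mid k$ and $n=1-k$, or $k$ is an odd square and $n=2-k$.*

*(c) If $(x,y)$ is a rational point with $y\neq0$ on $y^\ell=x(x+1)\cdots(x+k-1)$, then $\ell=2$ and $x=n/2$ with $n$ as in (b).*

Parts (a) and (b) prove the two conjectures stated in the introduction of [P2] for large $k$. Part (c) settles, for large $k$, the corrected form of Sander's conjecture [San] (see [P1]). We do not compute $k_0$. The stronger conjecture that (1) has no positive solutions for any $k\ge4$ remains open for $35\le k<k_0$.

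### Method

Write $n+id=a_iX_i$, where $a_i$ is the $k$-smooth part and $\pm X_i$ is an $\ell$-th power. A classical device, used recently by Tao [T, Lemmas 3.2 and 4.3], is to bound the $a_i$ on average and extract a linear relation with small coefficients. We use many such relations together to determine the structure of the sequence $(a_i)$.

1. Most $a_i$ are comparable to $k$. For bounded $\ell$, Faltings's theorem then finishes the proof. This follows the strategy of Pratt [P1, P2], but our bound for the $a_i$ is uniform in $\ell$.
2. For large $\ell$, most $X_i$ occur in ternary equations with *bounded* coefficients. As in [BS], we attach Frey curves to these. Level lowering shows that the $X_i$ occupy only $p^{1/2+o(1)}$ classes modulo small primes $p$.
3. An incidence theorem over $\mathbb F_p$ strengthens this enough to force the points $(a_i,i)$ to lie locally on few lines. This property propagates from each scale to a much larger one. In the end there is one rational number of small height that is congruent to $n/d$ modulo most primes up to $k$.
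4. It follows that, on a suitable set of indices, $X_i$ is an affine function of $1/(vi-c)$. A harmonic progression among the numbers $vi-c$ then gives three $\ell$-th powers in arithmetic progression, contradicting a theorem of Darmon and Merel.

## 2. Quoted results

Besides standard estimates for primes, we use the following theorems.

**(DM)** (Darmon and Merel [DM].) If $\ell$ is an odd prime, no three distinct nonzero $\ell$-th powers of integers form an arithmetic progression.

**(KM)** (A weak form of Kelley and Meka [KM].) A subset of $\{1,\dots,N\}$ with no nontrivial three-term progression has $O(N/\log^3(2N))$ elements.

**(BGP)** (A weak form of Bombieri, Granville and Pintz [BGP].) A nonconstant $N$-term progression of integers contains $O(N^{3/4})$ squares. The implied constant is absolute.

**(F)** (Faltings [F].) A curve of genus at least $2$ over $\mathbb Q$ has finitely many rational points.

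**(LL)** (Modularity, Mazur's irreducibility theorem and Ribet's level lowering; see [BS, §§2–3].) Let $\ell\ge7$ be prime. Suppose that $\alpha_0x_0^\ell+\alpha_1x_1^\ell+\alpha_2x_2^\ell=0$ in integers, with the three terms nonzero and pairwise coprime. Let
$$E:\ y^2=x(x-\alpha_0x_0^\ell)(x+\alpha_1x_1^\ell).$$
Then there are a weight $2$ newform $f$ of level dividing $2^8\alpha_0\alpha_1\alpha_2$, and a prime $\lambda\mid\ell$ of its coefficient field, such that
$$\operatorname{tr}_p(E)\equiv c_p(f)\pmod\lambda\qquad\text{for all primes }p\nmid 2\ell\alpha_0\alpha_1\alpha_2x_0x_1x_2 .$$
Here $\operatorname{tr}_p(E)=p+1-\#E(\mathbb F_p)$, and $c_p(f)$ is the $p$-th coefficient of $f$.

**(DL)** (Deuring; see Lenstra [L, Proposition 1.9].) For $p>3$, the elliptic curves over $\mathbb F_p$ with a given number of points have $O(\sqrt p\log^2p)$ distinct $j$-invariants.

**(SZ)** (A special case of Stevens and de Zeeuw [SZ, Theorem 4].) Let $U,V\subseteq\mathbb F_p$ and $N\ge1$ satisfy $|U|\le|V|$, $|U||V|^2\le N^3$ and $|U|N\le p^{3/2}$. Then any $N$ distinct lines have
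$$O\big(|U|^{3/4}|V|^{1/2}N^{3/4}+N\big)$$
incidences with $U\times V$.

## 3. The smooth parts

In Sections 3–7 we assume the hypotheses of Theorem 2. We may suppose that $\ell$ is prime.

Fix $A$ and put $\varepsilon=1/100$. We shall choose constants $C,Y_0,Y_1,H$ in this order, each sufficiently large in terms of $A$ and its predecessors. We take $k$ large in terms of all of them. Implied constants may depend on $A$ and on constants already fixed, but never on $k,n,d,\ell$ or $S$.

The letters $p,q$ denote primes. For a set $\mathcal R$ of primes, put $\sigma(\mathcal R)=\sum_{p\in\mathcal R}1/p$.

Put $t_i=n+id$. Then $\gcd(t_i,d)=1$ and $\gcd(t_i,t_j)\mid i-j$. For $i\in S$ write
$$t_i=a_iX_i,$$
where $a_i$ is the largest positive divisor of $t_i$ with $P(a_i)\le k$. The $X_i$ are pairwise coprime and have no prime factor $\le k$. By (2), each $|X_i|$ is an $\ell$-th power. If $\ell$ is odd, so is $X_i$.

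For each $p\le k$, choose $i_p\in S$ maximizing $\operatorname{ord}_p(t_i)$. Let $J$ be the set $S$ with all the $i_p$ removed, so that $|J|=k-O(k/\log k)$. For $i\in J$ we have $\operatorname{ord}_p(a_i)\le \operatorname{ord}_p(i-i_p)$. Since $i_p!\,(k-1-i_p)!$ divides $k!$, we obtain Erdős's relation $\prod_{i\in J}a_i\mid k!$.

We also have $\operatorname{ord}_p(k!)\ge k/(2p)$ for $p\le k$. Hence, if $J'\subseteq J$ and $\mathcal B$ is a set of primes $p\le k$ dividing no $a_i$ with $i\in J'$, then
$$\sum_{i\in J'}\log a_i+\frac k2\sum_{p\in\mathcal B}\frac{\log p}{p}\le k\log k. \tag{3}$$

**Lemma 4.** *We have*
$$\sum_{i\in J}|\log(a_i/k)|\ll k\qquad\text{and}\qquad\sum_{p\le k,\ p\mid d}\frac{\log p}p\ll1 .$$

*Proof.* Fix $a\le k$. The indices $i$ with $a_i=a$ are congruent modulo $a$. The corresponding $X_i$ therefore lie in a progression of difference $d$ and length $\lceil k/a\rceil$. Their number is
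$$\ll \frac{k/a}{\log^3(2k/a)}.$$
For odd $\ell$ this follows from (DM) and (KM). For $\ell=2$ it follows from (BGP), applied to the progression and to its negative. Thus
$$\sum_{i\in J,\ a_i\le k}\log(k/a_i)\ll\sum_{a\le k}\frac{k}{a\log^2(2k/a)}\ll k .$$
On the other hand, (3) gives
$$\sum_{i\in J}\log(a_i/k)+\frac k2\sum_{p\le k,\ p\mid d}\frac{\log p}p\le(k-|J|)\log k\ll k .$$
Adding twice the first estimate to the second proves both claims. ∎

Fix an integer $C\ge2$ such that the set
$$I=\{i\in J:\ k/C\le a_i\le Ck\}$$
has at least $(1-\varepsilon/10)k$ elements. A given value $a$ is taken by $a_i$ for at most $\lceil k/a\rceil\le C$ indices $i\in I$.

The next lemma is Turán's variance argument.

**Lemma 5.** *Let $\mathcal R$ be a nonempty set of primes $p\le\sqrt k$ not dividing $d$. For all but $O(k/\sigma(\mathcal R))$ indices $0\le i<k$, the term $t_i$ is divisible by a prime in $\mathcal R$.*

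*Proof.* Put $\sigma=\sigma(\mathcal R)$, and let $\omega_i$ count the primes of $\mathcal R$ dividing $t_i$. Then
$$\sum_i\omega_i=k\sigma+O(|\mathcal R|),\qquad\sum_i\omega_i(\omega_i-1)\le k\sigma^2+|\mathcal R|^2. \tag{4}$$
Since $\sigma\le|\mathcal R|$ and $|\mathcal R|^2\le k\sigma$, we get $\sum_i(\omega_i-\sigma)^2\ll k\sigma$. Each index with $\omega_i=0$ contributes $\sigma^2$ to this sum. ∎

### Cells

Let $K$ be a power of $2$ and let $g\ge1$ be an integer. We call
$$\Gamma(K,g)=\{i\in I:\ a_i=gq_i\text{ for a prime }q_i\in(K,2K]\}$$
a *cell of scale $K$*. The notation $q_i$ always refers to the cell under discussion. A nonempty cell has
$$\frac k{2CK}\le g\le\frac{Ck}K. \tag{5}$$
If $i,j\in\Gamma(K,g)$, then $s_{ij}=(j-i)/g$ is an integer, and
$$q_jX_j-q_iX_i=s_{ij}d,\qquad |s_{ij}|\le2CK. \tag{6}$$
For large $Y$ put $Y^*=\exp((\log Y)^2)$. A *$Y$-cell* is a cell whose scale lies in $[Y,Y^*]$.

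**Lemma 6.** *Let $Y$ be sufficiently large in terms of $A$ and $C$, with $Y^*\le\sqrt k$. Suppose that $F\subseteq I$ meets each $Y$-cell in at most $K^{0.95}$ elements, where $K$ is the scale of the cell. Then $|F|\ll k/\log\log Y$. The implied constant depends only on $A$ and $C$.*

*Proof.* By Mertens's theorem and Lemma 4, the primes in $(2Y,Y^*]$ not dividing $d$ have reciprocal sum $\log\log Y+O(1)$. By Lemma 5, all but $O(k/\log\log Y)$ elements of $I$ therefore lie in a $Y$-cell.

By (5), there are at most $Ck/K$ nonempty cells of scale $K$. Summing over powers of two $K\ge Y$, the number of elements of $F$ lying in $Y$-cells is at most $\sum_K CkK^{-0.05}\ll kY^{-0.05}$. ∎

Let $I_1$ be the set of $i\in I$ lying in a $Y_0$-cell with at least six elements. By Lemma 6, applied to $I\setminus I_1$, we may fix $Y_0$ so that
$$|I_1|\ge(1-\varepsilon/5)k .$$

## 4. Equations with bounded coefficients

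**Lemma 7.** *If $\ell\le\ell_0$ and $k$ is sufficiently large in terms of $A$ and $\ell_0$, then $|n|+kd\ll k$.*

*Proof.* For $i\in I_1$, choose five other elements $j$ of a $Y_0$-cell containing $i$. Put $x=d/(q_iX_i)$. By (6), we have $1+s_{ij}x=q_jX_j/(q_iX_i)$. So $x$ is the abscissa of a rational point on a curve
$$\gamma y^\ell=\prod_j(1+s_{ij}x),\qquad\gamma=\pm\prod_j\frac{q_j}{q_i}.$$
The right side has five distinct roots. By the Riemann–Hurwitz formula, the genus $\mathfrak g$ satisfies $2\mathfrak g-2\ge-2\ell+5(\ell-1)>0$.

These curves belong to a finite list depending only on $C,Y_0,\ell_0$. By (F), the number of values taken by $X_i$ on $I_1$ is bounded in terms of these constants. By coprimality, each value other than $\pm1$ is taken at most once.

Thus $|t_i|=a_i\le Ck$ for at least $k/2$ indices. This gives $d\ll1$, and then $|n|\ll k$. ∎

For large exponents we use the following substitute.

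**Lemma 8.** *Let $\ell\ge17$. For every prime $p<\min(k,\ell)$ not dividing $d$, the set*
$$V_p=\{X_i\bmod p:\ i\in I_1\}$$
*has $O(\sqrt p\log^2p)$ elements.*

*Proof.* We may assume $p>4CY_0^*$. For each $i\in I_1$, choose two other elements $j,j'$ of a $Y_0$-cell containing $i$. Put $s=s_{ij}$ and $s'=s_{ij'}$. By (6),
$$(s'-s)q_iX_i-s'q_jX_j+sq_{j'}X_{j'}=0 .$$
The three coefficients are nonzero and bounded. Divide the equation by their greatest common divisor.

The three terms are then pairwise coprime. Indeed, a prime dividing two of them divides all three. If it is at most $k$, it divides all three coefficients. If it exceeds $k$, it divides both $X_i$ and $X_j$. Both cases are impossible.

By (LL) we obtain a Frey curve $E_i$, a newform $f$ of bounded level, and a prime $\lambda\mid\ell$. Give $i$ the *label* $(q_i,s,s',f,\lambda)$. There are $O(1)$ possible newforms. Each coefficient field has bounded degree, and so has $O(1)$ primes above $\ell$. Hence there are $O(1)$ labels, uniformly in $\ell$.

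The prime $p$ divides neither $2\ell$ nor any of the three terms. So the label determines $\operatorname{tr}_p(E_i)$ modulo $\ell$. By Hasse's bound and the inequality $4\sqrt p<\ell$, it determines $\operatorname{tr}_p(E_i)$ itself.

By (DL), each label allows $O(\sqrt p\log^2p)$ values for the $j$-invariant of $E_i$ modulo $p$. Each of these allows at most six values modulo $p$ for the Legendre parameter
$$\frac{s'q_jX_j}{(s'-s)q_iX_i}=\frac{s'}{s'-s}\Big(1+\frac{sd}{q_iX_i}\Big).$$
Since $p\nmid ss'(s'-s)q_id$, this parameter and the label determine $X_i\bmod p$. ∎

## 5. Concentration to a large modulus

Let $Y_1$ be a large constant. We fix it in the proof of Proposition 13, and until then implied constants do not depend on it. By Lemma 7 with $\ell_0=Y_1$, **we may assume from now on that $\ell>Y_1$.**

Let $I_2$ be the set of $i\in I_1$ lying in a $Y_1$-cell that contains at least $Y_1^{1/2}$ elements of $I_1$. By Lemma 6,
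$$|I_1\setminus I_2|\ll k/\log\log Y_1. \tag{7}$$

**Lemma 9.** *Let $Y_1^{1/8}\le z\le Y_1^{1/2}$. The set $I_2$ can be partitioned into at most $e^{z/100}$ classes with the following property. For each class there is an integer $Q\ge e^z$, coprime to $d$, such that $X_i\bmod Q$ is constant on the class.*

*Proof.* Put $m=\lfloor z^{0.999}\rfloor$. For each $i\in I_2$, choose distinct $j_1,\dots,j_m\in I_1$ in one $Y_1$-cell containing $i$. Define the *type* of $i$ to be
$$\big(q_i;\ (q_{j_1},s_{ij_1}),\dots,(q_{j_m},s_{ij_m})\big).$$
Each entry has absolute value at most $2CY_1^*$, and $\log(5CY_1^*)\le65\log^2z$. So the number of types is at most
$$\exp\big(65(2m+1)\log^2z\big)\le e^{0.001z}.$$
Fix a type that occurs, and write it as $(q;(q^{(1)},s_1),\dots,(q^{(m)},s_m))$. The $s_r$ are distinct.

*Choice of $Q$.* By Mertens's theorem and Lemma 4, there is a constant $C'$, depending only on $A$, such that
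$$\sum_{z<p\le C'z,\ p\nmid d}\frac{\log p}{p}\ge2 .$$
These primes therefore satisfy $\sum\log p\ge2z$. They are less than $Y_1$. Hence Lemma 8 applies to them, and none of them equals $q$.

Discard those primes that divide more than $m/2$ of the differences $s_r-s_{r'}$ with $r<r'$. Comparing with the product of all these differences, we see that the discarded primes satisfy $\sum\log p\le65m\log^2z\le z$. From the remaining primes, form a squarefree integer $Q$ with $e^z\le Q\le e^{2z}$.

*Counting residues.* Let $p\mid Q$. The $s_r$ occupy at least $m/2$ classes modulo $p$. Consider the lines
$$q^{(r)}y=qx+s_rd\qquad(1\le r\le m)$$
in $\mathbb F_p^2$. The $r$-th line meets the $x$-axis only at $x=-s_rd/q$. So the number $N$ of distinct lines satisfies $m/2\le N\le m$.

Let $U\subseteq V_p$ be the set of residues $X_i\bmod p$, as $i$ runs over the indices of our type. By (6), each of the lines contains at least $|U|$ points of $U\times V_p$. Lemma 8 gives $|V_p|\le z^{0.501}$, so the hypotheses of (SZ) hold. Hence
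$$|U|N\ll|U|^{3/4}|V_p|^{1/2}N^{3/4}+N .$$
It follows that $|U|\ll|V_p|^2/N+1\ll z^{0.003}$, and so $|U|\le p^{0.004}$.

Thus $X_i\bmod Q$ takes at most $Q^{0.004}\le e^{0.008z}$ values on this type. Partition $I_2$ first by type and then by this residue. ∎

## 6. Rigidity

Put $Y_2=\exp(Y_1^{1/8})$ and
$$\Sigma=\{(u,v)\in\mathbb Z^2:\ |u|\le2CY_2^*,\ 1\le v\le Y_2^*\}.$$
Then $|\Sigma|\le(Y_2^*)^3$. In this section a *line* is a set of the form
$$\{i\in I:\ vi-ua_i=c\},\qquad(u,v)\in\Sigma,\ c\in\mathbb Z .$$
Every index on this line satisfies
$$a_i(vX_i-ud)=vn+cd. \tag{8}$$

**Lemma 10.** *The intersection of $I_2$ with a $Y_2$-cell of scale $K$ is covered by at most $K^{0.04}$ lines.*

*Proof.* The number $z=3\log K$ lies between $3Y_1^{1/8}$ and $3Y_1^{1/4}$. Lemma 9 therefore splits the intersection into at most $K^{0.03}$ classes. On each class, $X_i$ is constant modulo some $Q\ge K^3$ coprime to $d$. It suffices to cover each class by at most $C$ lines.

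If $q_i$ is constant on the class, the class has at most $C$ elements. Each of them lies on a line with $(u,v)=(0,1)$.

Otherwise, choose $i,j$ in the class with $q_j>q_i$, and put $(u,v)=(s_{ij},q_j-q_i)\in\Sigma$. For every $j'$ in the class, (6) gives
$$vX_i\equiv ud,\qquad(q_{j'}-q_i)X_i\equiv s_{ij'}d\pmod Q .$$
So $Q$ divides $vs_{ij'}-u(q_{j'}-q_i)$. This integer has absolute value at most $4CK^2<Q$, and hence vanishes. Multiplying by $g$ gives $vj'-ua_{j'}=vi-ua_i$. The whole class therefore lies on one line. ∎

Call $i\in I$ *$Y$-aligned* if there are $(u,v)\in\Sigma$ and a power of two $K\in[Y,Y^*]$ such that $vX_i-ud$ is divisible by at least $K^{3/4}$ primes in $(K,2K]$ that do not divide $d$.

The next lemma passes from lines to alignment. The one after it passes back to lines, at a much larger scale.

**Lemma 11.** *Let $Y\ge Y_2$, $Y^*\le\sqrt k$ and $F\subseteq I$. Suppose that the intersection of $F$ with each $Y$-cell is covered by at most $K^{0.04}$ lines, where $K$ is the scale of the cell. Then all but $O(k/\log\log Y)$ elements of $F$ are $Y$-aligned.*

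*Proof.* Suppose that a line meets a $Y$-cell in more than $K^{0.9}$ indices. By (8), the integer $q_j(vX_j-ud)$ is the same for all these indices $j$. They give at least $K^{0.9}/C$ distinct primes $q_j$, and none of these divides $d$. For each such index $i$, every $q_j\ne q_i$ divides $vX_i-ud$. So all these indices are $Y$-aligned.

The elements of $F$ that are not $Y$-aligned therefore meet each $Y$-cell in at most $K^{0.94}$ elements. Apply Lemma 6. ∎

**Lemma 12.** *Let $Y\ge Y_2$, and let $g$ be a positive integer with $k/g\le\exp(Y^{1/4})$. Then the $Y$-aligned indices $i$ with $g\mid a_i$ are covered by at most $(Y^*)^4$ lines.*

*Proof.* Fix $(u,v)$ and $K$, and consider the indices with $g\mid a_i$ that are aligned with these parameters. For each of them, put $c_i=vi-ua_i$. Let $\mathcal P_i$ be the set of primes in $(K,2K]$ that divide $vX_i-ud$ but not $d$, so that $|\mathcal P_i|\ge K^{3/4}$.

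For two such indices, $(c_i-c_j)/g$ is an integer of absolute value at most
$$3C^2Y_2^*\,k/g\le\exp(2Y^{1/4}).$$
By (8),
$$\frac{a_i}g(vX_i-ud)-\frac{a_j}g(vX_j-ud)=d\,\frac{c_i-c_j}g .$$
So every prime in $\mathcal P_i\cap\mathcal P_j$ divides $(c_i-c_j)/g$. If $c_i\ne c_j$, it follows that
$$|\mathcal P_i\cap\mathcal P_j|\le2Y^{1/4}/\log K\le K^{1/4}.$$

Suppose that $r=\lceil2K^{1/4}\rceil$ of the indices had distinct values $c_i$. The union of their sets $\mathcal P_i$ would have at least $rK^{3/4}-\binom r2K^{1/4}>K$ elements, which is impossible. So $c_i$ takes at most $2K^{1/4}$ values.

Summing over $(u,v)$ and $K$ gives at most $|\Sigma|Y^*\le(Y^*)^4$ lines. ∎

**Proposition 13.** *The constant $Y_1$ can be fixed so that the following holds with $w=Y_2^*$. There are coprime integers $v,c$ with $1\le v\le w$ and $|c|\ll k$, and a set $F\subseteq I$ with $|F|\ge(1-\varepsilon)k$, such that every prime $p>w$ dividing some $a_i$ with $i\in F$ also divides*
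$$D=vn+cd .$$

*Proof.* **Step 1: few lines cover most indices.** For $r\ge2$ put $Y_{r+1}=(Y_r^*)^{100}$. Then $\log\log Y_{r+1}\ge2\log\log Y_r$. Let $R>2$ be the first index with $Y_R\ge(\log k)^4$. We have
$$\log Y_R^*\ll(\log\log k)^4,$$
and in particular $Y_R^*\le\sqrt k$.

Let $F_2$ be the set of $Y_2$-aligned elements of $I_2$. For $2\le r<R$, let $F_{r+1}$ be the set of $Y_{r+1}$-aligned elements of $F_r$. Lemmas 10 and 11 give $|I_2\setminus F_2|\ll k/\log\log Y_2$.

By (5), a nonempty $Y_{r+1}$-cell $\Gamma(K,g)$ has
$$k/g\le2CY_{r+1}^*=2C\exp(10^4\log^4Y_r)\le\exp(Y_r^{1/4}).$$
By Lemma 12, its intersection with $F_r$ is covered by at most $(Y_r^*)^4\le K^{0.04}$ lines. Lemma 11 now gives $|F_r\setminus F_{r+1}|\ll k/\log\log Y_{r+1}$.

These bounds decrease geometrically. Together with (7), they give $|I_1\setminus F_R|\ll k/\log\log Y_1$. We now fix $Y_1$ so large that all the preceding estimates hold, and also
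$$|F_R|\ge(1-\varepsilon/2)k,\qquad w\ge100,\qquad\sum_{w<p\le k,\ p\mid d}\frac1p\le\varepsilon. \tag{9}$$
The last inequality is possible by Lemma 4.

Since $k\le\exp(Y_R^{1/4})$, Lemma 12 applies with $g=1$. So $F_R$ is covered by a family of $N\le\exp(O((\log\log k)^4))$ nonempty lines. Fix parameters $(u,v,c)$ for each of them. These satisfy $|c|\ll k$. Call $c/v$ the *intercept* of the line.

**Step 2: one intercept dominates.** Let $\Delta$ be the product of all the nonzero numbers $|vc'-v'c|$ arising from pairs of lines in the family. It has $O(N^2\log k)$ prime factors. Their reciprocal sum is therefore $O(\log\log\log k)$.

Let $\mathcal R$ be the set of primes $p\le\sqrt k$ not dividing $d\Delta$. By Lemma 4, we have $\sigma:=\sigma(\mathcal R)\gg\log\log k$.

A prime dividing both $vn+cd$ and $v'n+c'd$ divides $d(vc'-v'c)$. So we can partition $\mathcal R$ into sets $\mathcal R_\beta$, indexed by the intercepts, such that every prime of $\mathcal R$ dividing $vn+cd$ lies in $\mathcal R_{c/v}$. (Primes dividing none of these numbers are assigned arbitrarily.) By (8), if $i$ lies on a line of the family with intercept $\beta$, then all primes of $\mathcal R$ dividing $t_i$ lie in $\mathcal R_\beta$.

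Suppose that $\sigma(\mathcal R_\beta)\le\sigma/2$ for every $\beta$. Then the sets $\mathcal R_\beta$ can be grouped into two disjoint unions, each with reciprocal sum at least $\sigma/4$. By Lemma 5, all but $o(k)$ terms $t_i$ have a prime factor in each union. This is impossible for $i\in F_R$.

So $\sigma(\mathcal R_\beta)>\sigma/2$ for some $\beta$. By Lemma 5 again, all but $o(k)$ elements of $F_R$ lie on lines with this intercept. Let $F$ be the set of these elements, and write $\beta=c/v$ in lowest terms.

Every line with intercept $\beta$ has parameters $(u,\mu v,\mu c)$ for an integer $1\le\mu\le w$. For $i$ on that line, (8) gives $a_i\mid\mu D$. The proposition follows. ∎

## 7. Proof of Theorem 2

Take $v,c,w,D,F$ from Proposition 13. If $D=0$, then $d=v$ and $n=-c$, so $|n|+kd\ll k$, as required. We assume that $D\ne0$ and derive a contradiction.

Call a prime $p\in(w,k]$ *good* if $p\mid D$, and *bad* otherwise. A good prime divides neither $v$ nor $d$. Let $\mathcal B$ be the set of bad primes. No bad prime divides $t_i$ for $i\in F$.

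**Lemma 14.** *We have $\sigma(\mathcal B)\le8\varepsilon$.*

*Proof.* The bad primes dividing $d$ contribute at most $\varepsilon$, by (9).

The bad primes $p\le\sqrt k$ not dividing $d$ contribute at most $2\varepsilon$. Otherwise, since $w\ge100$, some set $\mathcal R$ of them would have reciprocal sum $\sigma\in(2\varepsilon,3\varepsilon]$. By (4), the number of terms divisible by a prime of $\mathcal R$ would be at least
$$\sum_i\Big(\omega_i-\binom{\omega_i}2\Big)\ge k\Big(\sigma-\frac{\sigma^2}2\Big)-O\big(\pi(\sqrt k)^2\big)>\varepsilon k .$$
This contradicts $|F|\ge(1-\varepsilon)k$.

Finally, (3) with $J'=F$ gives
$$\sum_{p\in\mathcal B}\frac{\log p}{p}\le2\varepsilon\log k+2\log C.$$
So the bad primes $p>\sqrt k$ contribute at most $5\varepsilon$. ∎

Put $m_i=vi-c$, so that
$$vt_i=D+m_id. \tag{10}$$
We shall find three indices for which the numbers $1/m_i$ form an arithmetic progression and the ratios $a_i/m_i$ are equal. We use the bound $\sum_{p>w}p^{-2}\le\varepsilon$.

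**Small primes.** Let $W=\prod_{p\le w}p^2$. Since $\gcd(n,d)=\gcd(v,c)=1$, each of the congruences $t_i\equiv0$ and $m_i\equiv0\pmod{p^2}$ has at most one solution $i$ modulo $p^2$. So there is an integer $i_0$ with $p^2\nmid t_{i_0}$ and $p^2\nmid m_{i_0}$ for all $p\le w$. For these primes, $\operatorname{ord}_p(t_i)$ and $\operatorname{ord}_p(m_i)$ are constant on the class $i\equiv i_0\pmod W$.

The interval $[-c,\,v(k-1)-c]$ has length at least $k-1$. It therefore contains an interval $\theta\cdot[M,M+k/4]$, where $\theta=\pm1$ and $k/8\le M\le C''k$ for a constant $C''$. Every integer in this subinterval that is congruent to $m_{i_0}$ modulo $vW$ equals $m_i$ for some $0\le i<k$ with $i\equiv i_0\pmod W$.

**A bounded progression.** Let $H$ be a large constant. We claim that there is an integer $h\in[H,2H]$ with $h\equiv1\pmod{vW}$ such that
$$h_1=h,\qquad h_2=h+vW,\qquad h_3=h+2vW$$
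are squarefree and have no bad prime factor.

There are $H/(vW)+O(1)$ candidates for $h$. For each of them, the $h_\nu$ have no prime factor $\le w$. By Lemma 14, the number of candidates that fail is at most
$$3(8\varepsilon+\varepsilon)\frac H{vW}+O(\pi(3H)).$$
Since $27\varepsilon<1$, the claim follows.

The $h_\nu$ are pairwise coprime, because their differences have only prime factors $\le w$. Thus $L=h_1h_2h_3$ is a squarefree product of good primes, and $L\le27H^3$. Put $L_\nu=L/h_\nu$. Then $L_\nu\equiv1\pmod{vW}$.

**Candidate triples.** Consider integers $g$ satisfying the following conditions.

1. $\theta g\in[Mh_3/L,\ (M+k/4)h_1/L]$.
2. $g\equiv m_{i_0}\pmod{vW}$.
3. For each $p\mid L$, we have $p\nmid g$, and $p^2\nmid D+gL_\nu d$ for $\nu=1,2,3$.

For large $H$, the interval in condition 1 has length at least $kH/(8L)\gg k$ and lies in $(0,k]$.

Condition 3 excludes at most three classes modulo each $p\mid L$. To see this, recall that $p\mid D$ and $p\nmid d$. For the index $\nu$ with $p\mid h_\nu$, the requirement follows from $p\nmid g$. For each of the other two indices, $p$ divides $L_\nu$ exactly once, so one class modulo $p$ is excluded.

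We may therefore fix one class modulo $vWL$ satisfying conditions 2 and 3. Let $G$ be the set of integers in this class that satisfy condition 1. Then $|G|\gg k$. Each $g\in G$ determines three indices $i_1,i_2,i_3\in[0,k)$, all congruent to $i_0$ modulo $W$, by
$$m_{i_\nu}=gL_\nu .$$

**Sieving.** Discard $g\in G$ if some $i_\nu\notin S$. This removes $O(k/\log k)$ elements. For each prime $p\in(w,k]$ not dividing $L$, also discard $g$ in the following cases:

* $p$ is bad and divides one of $g,t_{i_1},t_{i_2},t_{i_3}$;
* $p$ is good and $p^2$ divides one of $g,t_{i_1},t_{i_2},t_{i_3}$.

By (10), these cases exclude at most four classes modulo $p$ and modulo $p^2$ respectively. (A prime dividing $d$ divides no $t_i$.) So the total number of discarded elements is at most
$$4(8\varepsilon+\varepsilon)|G|+O(k/\log k)<|G| .$$
Fix a surviving $g$, and let $i\in\{i_1,i_2,i_3\}$.

A bad prime divides neither $t_i$ nor $m_i$. By (10), a good prime divides $t_i$ if and only if it divides $m_i$, and by construction its square divides neither. Also, $m_i$ has no prime factor greater than $k$. Therefore
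$$\frac{a_i}{m_i}=\theta\prod_{p\le w}p^{\operatorname{ord}_p(t_i)-\operatorname{ord}_p(m_i)} .$$
This is the same nonzero rational number $\kappa$ for all three indices. By (10),
$$X_{i_\nu}=\frac{t_{i_\nu}}{a_{i_\nu}}=\frac1{v\kappa}\Big(d+\frac{D}{gL}\,h_\nu\Big)\qquad(\nu=1,2,3).$$
Since $D\ne0$, these are three distinct nonzero $\ell$-th powers in arithmetic progression. This contradicts (DM).

Hence $|n|+kd\ll_A k$ in all cases. For large $k$ this gives $|X_i|<k^2$. Since $|X_i|$ is an $\ell$-th power with no prime factor $\le k$, we conclude that $X_i=\pm1$ for every $i\in S$. Theorem 2 is proved. ∎

## 8. Proofs of Theorem 1 and Corollary 3

Suppose that (2) holds with $S=\{0,\dots,k-1\}$, and let $T=\max|t_i|$. By Theorem 2, we have $d\ll1$ and $(k-1)d/2\le T\ll k$, and no term has a prime factor greater than $k$.

By the prime number theorem in progressions with bounded modulus, there is a prime $p\equiv T\pmod d$ in $(T-k/100,T]$. One of $\pm p$ is a term, so $p\le k$. Thus $T\le1.01k$ and $d\le2$. Any prime in $(k,T]$ would then also occur as a term, up to sign. So there is no such prime, which proves (a).

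Now suppose that (1) holds with $y\neq0$. Since $p>T/2$, the only possible terms divisible by $p$ are $\pm p$. Both must occur, and $\ell=2$. In particular the terms are not all positive, which proves Theorem 1.

The terms change sign and none is zero, so $d=2$. They are therefore the odd integers from $-T_1$ to $T_2$, for some positive odd $T_1,T_2$ with $T_1+T_2=2k-2$. After removing the pairs $\pm t$, we are left with $r=|T_1-T_2|/2$ consecutive odd numbers whose product is a square in absolute value. This is impossible for $r\ge3$, by Saradha [Sar, Corollary 1]. It is impossible for $r=2$, since $t(t+2)=(t+1)^2-1$. The number of negative terms must also be even. Two cases remain.

* If $r=0$, then $n=1-k$ and $4\mid k$.
* If $r=1$, then $\max(T_1,T_2)=k$ is an odd square. So $k\equiv1\pmod 8$, and the sign condition forces $n=2-k$.

This proves (b). The same use of Saradha's theorem appears in [P2].

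For (c), write $x=n/d$ in lowest terms with $d\ge 1$. The fraction $\prod_i(n+id)/d^k=y^\ell$ is in lowest terms, so its numerator is a nonzero $\ell$-th power. Now apply (b). ∎
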